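\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\sbar}{\bar\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\RR}{\mathrm{RR}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[The Duflo character and the second Betti number]{The Duflo character and the second Betti number of a hyperk\"ahler manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Atiyah class of a holomorphic symplectic manifold behaves like the structure
tensor of a Lie algebra with a scalar product. In the first section we apply a Hodge
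index inequality to the square of this tensor. It follows that a compact irreducible
hyperk\"ahler manifold of complex dimension $2n\ge4$ has $b_2\le 2n^2+5n+5$.
In the second section the Duflo character turns the inequality into the
positivity of $\ch_4$, conjectured by Sawon and by Beckmann and Song.
In the last section we deduce the sharp bound $b_2\le 23$ in complex dimension six.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{M} Markarian treats the Chevalley--Eilenberg algebra of a Lie algebra with a
scalar product as a symplectic $dg$-manifold, whose Atiyah class is given by the
structure tensor. Contractions of this tensor with the scalar product produce the Duflo
character, which is also the value of his Wilson loop invariant on the unknot. He
remarks that the calculation has a counterpart on a complex symplectic manifold; the
dictionary between the two settings goes back to \cite{RW} and \cite{K}.
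We study similar contractions on a compact hyperk\"ahler manifold, where they are
in addition subject to inequalities.

The problem we consider is to bound the second Betti number of a compact irreducible
hyperk\"ahler manifold $X$ of complex dimension $2n\ge 4$. We prove that
$$
b_2(X)\le 2n^2+5n+5 \quad\text{for all } n\ge2,
\qquad\qquad
b_2(X)\le 23 \quad\text{for } n=3 .
$$
The second bound is attained by the Hilbert cube of a K3 surface. For $n\ge4$ we do not
expect the first bound to be sharp, as the known examples have $b_2\le24$.

For $n=2$ the bound $b_2\le23$ is due to Beauville and Guan, see \cite{Gu}. For $n\ge3$
all explicit bounds known to us are conditional, and they are of two kinds.
In \cite{S1}, \cite{Ku} and \cite{KL} one combines Salamon's relation \cite{Sal} with an
unproved hypothesis on the Looijenga--Lunts--Verbitsky decomposition of the cohomology.
This is how the number $23$ for sixfolds was predicted. In \cite{BS} and \cite{S2} the
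number $b_2$ is bounded in terms of the Riemann--Roch polynomial, provided that the
Fujiki constant of $\ch_4$ is positive, and this positivity is conjectured there.
The finiteness theorem of \cite{E} concerns manifolds with a Lagrangian fibration and
gives no explicit number.

In the first section we attach to $X$ a number $\rho$ and estimate it from both
sides. The upper estimate is the one of \cite{BS} and \cite{S2}. The lower estimate,
Proposition \ref{lower}, is the main new step. Hodge--Riemann relations were applied to
Rozansky--Witten classes before, in \cite{Gu}, \cite{J}, \cite{BS} and \cite{S2}, but for
classes in $H^*(X,\mathbb C)$. We apply them to a class with coefficients in a tensor
bundle which is not a bundle of differential forms.

In the second section we express $\rho$ through characteristic classes. The tool is
the wheeling identity for the Duflo character, in the form given to it in \cite{HS} and
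\cite{N}. This proves the positivity of $\ch_4$ in all dimensions.

The third section is about sixfolds. There the integral of the Duflo character is a linear function of the Hodge numbers, and our lower
bound for it replaces the hypothesis of \cite{S1}. The result is Proposition \ref{six}.

Throughout, $X$ is a simply connected compact K\"ahler manifold of complex
dimension $d=2n\ge4$ such that $H^0(X,\Omega^2)$ is spanned by a symplectic form $\sigma$.

\section{The square of the structure tensor}

\subsection{Tensors}

Fix a Ricci-flat K\"ahler metric on $X$. Its holonomy group is $Sp(n)$, and
$H^*(X,\OO)=\mathbb C[\sbar]/\sbar^{n+1}$, see \cite{B}. Let $J$ be a parallel orthogonal
complex structure anticommuting with the given one. The curvature $K$ of the
Levi-Civita connection $\nabla$ commutes with $J$ and satisfies $K(Jv,Jw)=K(v,w)$.

Let $T$ be the holomorphic tangent bundle and $\eps$ the standard symplectic matrix,
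so that $\eps^2=-1$. After rescaling $\sigma$, there are local unitary frames $e_i$ of $T$
whose dual frames satisfy
$$
\sigma=\tfrac12\eps_{ij}\,e^i\wedge e^j,\qquad Je^i=\eps_{ij}\bar e^j .
$$
We use only such frames, and we sum over repeated indices.

Denote by $\A^q_k$ the space of $(0,q)$-forms with values in $(T^*)^{\otimes k}$.
The components $\xi_{i_1\dots i_k}$ of an element are $(0,q)$-forms, and they are
multiplied by the wedge product. Raise indices by the rule $t^i=\eps_{ij}t_j$ and put
$$
\la\xi,\eta\ra=\xi_{i_1\dots i_k}\,\eta^{i_1\dots i_k}.
$$
Such contractions commute with $\db$, because $\sigma$ is holomorphic. We have
$\la\sigma,\sigma\ra=d$, and $\la\sigma,A\ra=\eps_{ij}A_{ij}$. A two-form
$A=\frac12A_{ij}e^i\wedge e^j$ satisfies
\begin{equation}
A\wedge\sigma^{n-1}=\frac{\la\sigma,A\ra}{2n}\,\sigma^n,\qquad
A^2\wedge\sigma^{n-2}=\frac{\la\sigma,A\ra^2-2\la A,A\ra}{4n(n-1)}\,\sigma^n .
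\label{wedge}
\end{equation}
Indeed, these are invariant polynomial identities, and they are clear for
$A=\sum_{a\le n}\lambda_a\,e^a\wedge e^{a+n}$.

For a complex tensor $t$ put $t^\dagger=J\bar t$, where $J$ acts on all slots, the form
slots included. This operation is parallel, antilinear and multiplicative, and
$$
(e^i)^\dagger=\eps_{ij}e^j,\qquad (\bar e^i)^\dagger=\eps_{ij}\bar e^j .
$$
It fixes $\sigma$ and $\sbar$ and commutes with contractions. Call a tensor with an even
number of slots \emph{real} if $t^\dagger=t$. Raising all indices of a real tensor
replaces its components by their complex conjugates. In particular, for even $k$
the form $\la\,,\ra$ is positive definite on the real elements of $(T^*)^{\otimes k}$.

For a $\db$-closed scalar $(0,2j)$-form $\eta$ with $j\le n$, let $[\eta]$ be the number
such that $\eta$ is cohomologous to $[\eta]\,\sbar^j$. Then
\begin{equation}
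[\eta]=\frac{\int_X\eta\wedge\sbar^{n-j}\wedge\sigma^n}{\int_X\sbar^n\wedge\sigma^n},
\label{number}
\end{equation}
and $[\eta\wedge\eta']=[\eta][\eta']$ for $(0,2)$-forms.
Define $\Lambda\colon\A^2_k\to\A^0_k$ by $\Lambda(\bar e^a\wedge\bar e^b)=\eps_{ab}/n$,
so that $\xi\wedge\sbar^{n-1}=(\Lambda\xi)\,\sbar^n$.
If $k$ is odd and $\xi\in\A^1_k$ is real, then $\Lambda\la\xi,\xi\ra=|\xi|^2/n$.
Hence
\begin{equation}
[\la\xi,\xi\ra]>0\quad\text{for every nonzero real $\db$-closed }\xi\in\A^1_k,\ k\text{ odd}.
\label{degone}
\end{equation}

\subsection{The index inequality}

The next proposition belongs to Verbitsky's Lefschetz theory for hyperholomorphic
bundles \cite{V1}. The case we need has a short direct proof.

\begin{prop}
Let $k$ be even and let $\xi\in\A^2_k$ be real and $\db$-closed. Suppose that all complete
contractions of the $k$ tensor indices of $\xi$ with $\eps$ vanish. Then
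$[\la\xi,\xi\ra]\le0$.
\label{index}
\end{prop}

\begin{proof}
For $f\in\A^0_k$ apply $J$ to the form slot of $\nabla^{1,0}f$ and put
$$
Pf=\db\,\big(J\nabla^{1,0}f\big)=\eps_{bc}\;\bar e^a\wedge\bar e^c\;\nabla^2_{\bar a,b}f .
$$
Using $(\nabla_vf)^\dagger=\nabla_{\bar v}(f^\dagger)$ and $\eps^2=-1$, we get
$$
(Pf)^\dagger=\eps_{bc}\;\bar e^a\wedge\bar e^c\;\nabla^2_{b,\bar a}(f^\dagger).
$$
This differs from $P(f^\dagger)$ by
$\pm\,\bar e^a\wedge\bar e^c\,K(J\bar e_c,\bar e_a)f^\dagger$. The difference vanishes,
since $K(Jv,w)$ is symmetric in $v$ and $w$. So $P$ commutes with $\dagger$.

The same symmetry gives $\sum_aK(e_a,\bar e_a)=0$. Therefore
$$
\Lambda Pf=\frac1n\sum_a\nabla^2_{\bar a,a}f=-\frac1{2n}\nabla^*\nabla f ,
$$
and the image of $\Lambda P$ is the orthogonal complement of the parallel sections.
Since the holonomy is $Sp(n)$, the first fundamental theorem of invariant theory shows
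that parallel sections of $(T^*)^{\otimes k}$ are linear combinations of products of
copies of $\sigma$. By assumption $\Lambda\xi$ is orthogonal to them. Hence
$\Lambda Pf=\Lambda\xi$ for some $f$. Replacing $f$ by $(f+f^\dagger)/2$, we may take it real.

The form $\xi'=\xi-Pf$ is real, is cohomologous to $\xi$, and has $\Lambda\xi'=0$.
At a given point write $\xi'=\sum\eta_\nu t_\nu$, where $t_\nu$ is an orthonormal
basis of real tensors. The scalar forms $\eta_\nu$ are real and $\Lambda\eta_\nu=0$.
By the complex conjugate of (\ref{wedge}), each $\eta_\nu^2\wedge\sbar^{n-2}$ is a
non-positive multiple of $\sbar^n$. As $\la\xi',\xi'\ra=\sum\eta_\nu^2$, formula
(\ref{number}) gives $[\la\xi,\xi\ra]=[\la\xi',\xi'\ra]\le0$.
\end{proof}

\begin{cor}
If $A\in\A^2_2$ is real and $\db$-closed, then $[\la A,A\ra]\le[\la\sigma,A\ra]^2/d$.
\label{lorentz}
\end{cor}

\begin{proof}
Apply Proposition \ref{index} to $A-\frac1d\la\sigma,A\ra\,\sigma$.
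\end{proof}

\subsection{Two estimates}

The structure tensor of $X$ is the element $R\in\A^1_3$ given by
$$
R_{ijk}=\sigma\big(K(\bar e_a,e_i)e_j,e_k\big)\,\bar e^a .
$$
It represents the Atiyah class of $T$, see \cite{K}. It is symmetric in $i,j$ by the
first Bianchi identity, and in $j,k$ because $\sigma$ is parallel. It is $\db$-closed
by the second Bianchi identity. It is real, because $K$ is fixed both by complex conjugation and
by $J$. Finally, $R\ne0$, as $X$ is not flat.

Contract two copies of $R$ along one, two and three indices:
$$
H_{ijkl}=R_{ijm}R_{kl}{}^{m},\qquad W_{ij}=R_{ikl}R_j{}^{kl},\qquad \theta=R_{ijk}R^{ijk}.
$$
These are real $\db$-closed $(0,2)$-forms. The tensor $H$ is symmetric in $i,j$ and in
$k,l$. The tensor $W$ is skew-symmetric, because the components of $R$ anticommute,
and $\la\sigma,W\ra=\theta$. By (\ref{degone}), $[\theta]>0$.

\begin{definition}
Put $\rho=[\la W,W\ra]/[\theta]^2$.
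\end{definition}

\begin{prop}
We have $\rho\ge\dfrac1{(2n+1)(n+3)}$.
\label{lower}
\end{prop}

\begin{proof}
Exchanging the two middle factors, which are one-forms, we obtain
\begin{equation}
\la H,H\ra=R_{ijm}R_{kl}{}^mR^{ij}{}_pR^{klp}
=-\big(R_{ijm}R^{ij}{}_p\big)\big(R_{kl}{}^mR^{klp}\big)=-\la W,W\ra .
\label{cross}
\end{equation}

Now calculate the same form by splitting off the traces of $H$. For a tensor $G$
symmetric in $i,j$ and in $k,l$, and for a skew-symmetric tensor $A$, put
$$
(cG)_{ik}=\eps_{jl}G_{ijkl},\qquad
(\iota A)_{ijkl}=A_{ik}\sigma_{jl}+A_{jk}\sigma_{il}+A_{il}\sigma_{jk}+A_{jl}\sigma_{ik}.
$$
Then
\begin{equation}
cH=W,\qquad c\,\iota A=(d+2)A+\la\sigma,A\ra\,\sigma,\qquad \la\iota A,G\ra=4\la A,cG\ra .
\label{traces}
\end{equation}
Let $W_0=W-\frac1d\theta\,\sigma$. Then $\la\sigma,W_0\ra=0$ and
$\la W_0,W_0\ra=\la W,W\ra-\theta^2/d$. Define $H_0$ by
\begin{equation}
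H=H_0+\frac1{d+2}\,\iota W_0+\frac{\theta}{2d(d+1)}\,\iota\sigma .
\label{weyl}
\end{equation}
By (\ref{traces}) we have $cH_0=0$, the three summands in (\ref{weyl}) are mutually
orthogonal, and
$$
\la H,H\ra=\la H_0,H_0\ra+\frac4{d+2}\,\la W_0,W_0\ra+\frac{2}{d(d+1)}\,\theta^2 .
$$
Together with (\ref{cross}) this gives
\begin{equation}
\la H_0,H_0\ra=\frac{2}{(d+1)(d+2)}\,\theta^2-\frac{d+6}{d+2}\,\la W,W\ra .
\label{key}
\end{equation}

The form $H_0$ is real and $\db$-closed. Its contractions in $i,j$ and in $k,l$ vanish
by symmetry, and the other ones vanish because $cH_0=0$. By Proposition \ref{index},
$[\la H_0,H_0\ra]\le0$. So (\ref{key}) yields $\rho\ge2/\big((d+1)(d+6)\big)$, which is the
statement.
\end{proof}

\begin{remark}
In cohomology $R$ satisfies the Jacobi identity \cite{K}. It says that $H$ is the symplectic
analogue of an algebraic curvature tensor, and (\ref{weyl}) is its decomposition into
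the Weyl, Ricci and scalar parts. The irreducibility of the holonomy is essential here:
a product of two K3 surfaces has $[\la W,W\ra]=0$, because $\la W,W\ra$ is a sum of
$(0,4)$-forms pulled back from the factors.
\end{remark}

The opposite estimate is an equivalent form of the inequality of \cite{BS} and \cite{S2},
which for $n=2$ goes back to \cite{Gu}. We include a proof in our notation.

\begin{prop}
We have $\rho\le\dfrac1{b_2+2n-2}$.
\label{upper}
\end{prop}

\begin{proof}
Regard harmonic $(1,1)$-forms as $\db$-closed elements of $\A^1_1$. They form a space of
dimension $h=b_2-2$. It is preserved by $\dagger$, since $J$ commutes with the Laplacian.
By (\ref{degone}) it has a basis of real elements $\alpha_1,\dots,\alpha_h$ such that
$[\la\alpha_s,\alpha_t\ra]=\delta_{st}$. Put $Q_{ij}=\sum_s\alpha_{s,i}\,\alpha_{s,j}$. Then
$$
[\la\sigma,Q\ra]=h,\qquad [\la Q,Q\ra]=-\sum_{s,t}[\la\alpha_s,\alpha_t\ra]^2=-h .
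$$

For a $\db$-closed $(0,1)$-form $\alpha$ with values in $T$ we have
$K\wedge\alpha=\db\,\partial^\nabla\alpha$, where $\partial^\nabla$ is the $(1,0)$-part of the
covariant exterior derivative. Thus the elements $R_{ikl}\,\alpha_s^i$ of $\A^2_2$ are
$\db$-exact. Up to sign, $\la W,Q\ra$ is the sum of their squares. Hence $[\la W,Q\ra]=0$.

Corollary \ref{lorentz}, applied to $W/[\theta]-tQ$ with $t\in\mathbb R$, gives
$$
\rho\le t^2h+\frac{(1-th)^2}{d}.
$$
For $t=1/(d+h)$ the right side is $1/(d+h)$.
\end{proof}

\begin{prop}
A compact irreducible hyperk\"ahler manifold of complex dimension $2n\ge4$ has
$$
b_2\le2n^2+5n+5 .
$$
\label{general}
\end{prop}

\begin{proof}
By Propositions \ref{lower} and \ref{upper}, $b_2+2n-2\le(2n+1)(n+3)$.
\end{proof}

For $n=2$ this is the bound $b_2\le23$ of \cite{Gu}. For $n=3,4,5$ it gives $38$, $57$ and $80$.

\section{The Duflo character}

\subsection{Wheeling}

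The odd Chern classes of $X$ vanish rationally, and
\begin{equation}
\td^{1/2}=\exp\Big(-\sum_{k\ge1}\frac{B_{2k}}{4k}\,\ch_{2k}\Big)
=1+\frac{c_2}{24}+\Big(\frac12\Big(\frac{c_2}{24}\Big)^2+\frac{\ch_4}{240}\Big)+\dots,
\label{duflo}
\end{equation}
where $B_{2k}$ are the Bernoulli numbers. This is the inverse of the Duflo character of
\cite{M}, with the traces $\mathrm{Tr}(\mathrm{Ad}^{2k})$ replaced by $(2k)!\,\ch_{2k}$.
Put
$$
\tau=\int_X\td^{1/2}.
$$
The wheeling identities \cite{BLT} for the Kontsevich integral of the unknot have the
following consequences. They are proved in \cite{HS} and \cite{N}; see also \cite{J}.

\begin{prop}[Hitchin--Sawon, Nieper-Wi{\ss}kirchen]
The number $\tau$ is positive. There are a positive multiple $\lambda$ of the
Beauville--Bogomolov form and a polynomial $\RR$ of degree $n$ such that for all
$\alpha\in H^2(X,\mathbb C)$
$$
\int_X\td^{1/2}e^\alpha=\tau\,\big(1+\lambda(\alpha)\big)^n,\qquad
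\int_X\td\;e^\alpha=\RR\big(\lambda(\alpha)\big).
$$
Moreover, $\RR(-4-\lambda)=(-1)^n\,\RR(\lambda)$.
\label{wheeling}
\end{prop}

\subsection{Positivity of $\ch_4$}

\begin{prop}
For all $\alpha\in H^2(X,\mathbb C)$,
\begin{equation}
\int_X\ch_4\;\frac{\alpha^{2n-4}}{(2n-4)!}=240\,n(n-1)\,\rho\,\tau\,\lambda(\alpha)^{n-2}.
\label{ch4}
\end{equation}
In particular, the Fujiki constant of $\ch_4$ is positive. The Riemann--Roch polynomial is
\begin{equation}
\RR(\lambda)=\tau\,\big(\lambda^n+2n\,\lambda^{n-1}+2n(n-1)(1-\rho)\,\lambda^{n-2}+\dots\big).
\label{rr}
\end{equation}
\label{positive}
\end{prop}

\begin{proof}
Put
$$
M_j(\alpha)=\int_X\Big(\frac{c_2}{24}\Big)^j\frac{\alpha^{2n-2j}}{(2n-2j)!},\qquad j=0,1,2,
$$
and let $L(\alpha)$ be the left side of (\ref{ch4}). Compare the homogeneous parts in the
first formula of Proposition \ref{wheeling}. By (\ref{duflo}),
\begin{equation}
M_0=\tau\lambda^n,\qquad M_1=n\,\tau\lambda^{n-1},\qquad
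\frac{M_2}2+\frac L{240}=\binom n2\tau\lambda^{n-2}.
\label{moments}
\end{equation}
As $\td$ is the square of $\td^{1/2}$, the three leading terms of $\RR$ are
$$
M_0,\qquad 2M_1,\qquad n(n-1)\,\tau\lambda^{n-2}+M_2 .
$$
In particular, $M_2$ is a constant multiple of $\lambda^{n-2}$. We find the constant by taking
$\alpha=\sigma+\sbar$, for which $\lambda(\alpha)>0$.

The $(2,2)$-form $w=\frac12W_{ij}\,e^i\wedge e^j$ is a nonzero constant multiple of
$\mathrm{Tr}(K\wedge K)$. So it represents a nonzero multiple of $c_2$. Let
$v=\int_X(\sigma\sbar)^n$. By (\ref{wedge}) and (\ref{number}),
$$
\int_Xw\,(\sigma\sbar)^{n-1}=\frac{[\theta]}{2n}\,v,\qquad
\int_Xw^2\,(\sigma\sbar)^{n-2}=\frac{[\theta]^2(1-2\rho)}{4n(n-1)}\,v .
$$
Only the term $(\sigma\sbar)^{k}/k!^2$ of $\alpha^{2k}/(2k)!$ contributes to the integrals $M_j$.
Hence
$$
\frac{M_0M_2}{M_1^2}=\frac{(n-1)!^4}{n!^2\,(n-2)!^2}\cdot\frac n{n-1}\,(1-2\rho)
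=\frac{n-1}n\,(1-2\rho).
$$
By (\ref{moments}), $M_2=n(n-1)(1-2\rho)\,\tau\lambda^{n-2}$. This gives both (\ref{ch4}) and (\ref{rr}).
The constant in (\ref{ch4}) is positive by Proposition \ref{lower}.
\end{proof}

\begin{example}
By (\ref{rr}) the number $\rho$ can be read off from the Riemann--Roch polynomial. For Hilbert schemes of
K3 surfaces one finds $\rho=(n+1)/\big(3(n+3)^2\big)$, and for generalized Kummer
varieties $\rho=1/(3n+3)$. The Hilbert square of a K3 surface has $\rho=1/25$, so it gives equality
in both Propositions \ref{lower} and \ref{upper}.
\end{example}

\begin{cor}
Let $n=3$. Then
$$
\tau=\frac1{2-6\rho}\ge\frac7{13},
$$
and the roots of $\RR$ are the three distinct negative real numbers $-2$ and $-2\pm\sqrt{12\rho}$.
\label{tau}
\end{cor}

\begin{proof}
By Proposition \ref{wheeling}, $\RR$ is an odd polynomial in $\lambda+2$. So (\ref{rr}) gives
$$
\RR(\lambda)=\tau\,\big((\lambda+2)^3-12\rho\,(\lambda+2)\big).
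$$
The equality $\RR(0)=\chi(\OO)=4$ now reads $\tau(2-6\rho)=1$. It remains to note that
$1/42\le\rho\le1/7$ by Propositions \ref{lower} and \ref{upper}, as $b_2\ge3$.
\end{proof}

\section{Sixfolds}

In this section $n=3$.

\subsection{Hodge numbers}

Put $u=y-2+y^{-1}$. By Serre duality
$$
E=\sum_{p,q}(-1)^{p+q}\,h^{p,q}\,y^{p-3}
$$
is a polynomial in $u$. For a polynomial $f=A+Bu+Cu^2+Du^3$ define
$$
S(f)=A-4B,\qquad F(f)=\frac A2-3B+23\,C .
$$
The first equality below is Salamon's relation \cite{Sal}.

\begin{prop}
We have $S(E)=0$ and $F(E)=4464-5760\,\tau$. In particular, $F(E)<1363$.
\label{hrr}
\end{prop}

\begin{proof}
Write the Chern roots of $T$ as $\pm x_1,\pm x_2,\pm x_3$ and put $z_i=-x_i^2$. With $z=-x^2$, let
\begin{align*}
\varphi(z)&=\frac{x^2}{2\cosh x-2}=1+\frac z{12}+\frac{z^2}{240}+\frac{z^3}{6048}+\dots,\\
\varphi(z)^{1/2}&=1+\frac z{24}+\frac{7z^2}{5760}+\frac{31z^3}{967680}+\dots .
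\end{align*}
Then $\td=\prod\varphi(z_i)$. Since $y^{-1}(1-ye^x)(1-ye^{-x})=u-(2\cosh x-2)$, the
Hirzebruch--Riemann--Roch formula takes the form
$$
E=\int_X\prod_{i=1}^3\big(z_i+u\,\varphi(z_i)\big).
$$
Let $m_3$, $m_{21}$ and $m_{111}$ be the integrals of the monomial symmetric functions in the $z_i$.
The coefficients of $E$ are
\begin{gather*}
A=m_{111},\qquad B=\frac{m_{111}}4,\qquad C=\frac{m_{21}}{240}+\frac{m_{111}}{48},\\
D=\frac{m_3}{6048}+\frac{m_{21}}{2880}+\frac{m_{111}}{1728}=\chi(\OO)=4 .
\end{gather*}
So $S(E)=0$, and hence $F(E)=23C-B$. On the other hand,
$$
5760\,\tau=\frac{31\,m_3}{168}+\frac{7\,m_{21}}{24}+\frac{5\,m_{111}}{12}=1116\,D+B-23\,C .
$$
This proves the second equality. The inequality follows from Corollary \ref{tau}.
\end{proof}

\subsection{The Looijenga--Lunts--Verbitsky decomposition}

Put $N=b_2+2$. We need the following facts from \cite{LL} and \cite{V2}; see also \cite[\S2]{GKLR}.
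The Lie algebra $\mathfrak{so}(N,\mathbb C)$ acts on $H^*(X,\mathbb C)$. In suitable
standard coordinates $(\mu_0,\mu_1,\dots)$ on its weights, $H^{p,q}$ is the sum
of the weight spaces with
$$
\mu_0=\frac{p+q}2-3,\qquad \mu_1=\frac{p-q}2 .
$$
Denote by $V_\mu$ the irreducible module of highest weight $\mu$ and by $V$ the standard module.
The subalgebra generated by $H^2(X,\mathbb C)$ is a submodule isomorphic to $V_{(3)}$.

Assume $N\ge26$, which is the only case we shall use. The spaces $H^{6,q}$ are zero or are spanned by
$\sigma^3\sbar^{q/2}$, so they lie in $V_{(3)}$. Since $p-3=\mu_0+\mu_1$, every irreducible
summand of a complement to $V_{(3)}$ has a highest weight with $\mu_0+\mu_1\le2$. The
summands with integral weights lie in the even cohomology. They are of the form
$$
V_{(2)},\qquad \Lambda^kV\quad(0\le k<N/2),\qquad \text{a half of }\Lambda^{N/2}V .
$$
The other summands lie in the odd cohomology. Each of them is a spin or half-spin module $\Sigma$, or
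the module $\Sigma'$ of highest weight $(\frac32,\frac12,\dots,\pm\frac12)$. The latter is obtained from
$V\otimes\Sigma$ by removing a spin or half-spin module.

For a module $U$ let $\chi_U$ be the sum of $y^{\mu_0+\mu_1}$ over its weights, counted with
multiplicities, and write $S(U)=S(\chi_U)$ and $F(U)=F(\chi_U)$. Then
\begin{equation}
E=\sum_{U\text{ even}}\chi_U-\sum_{U\text{ odd}}\chi_U ,
\label{sum}
\end{equation}
where $U$ runs over the irreducible summands of $H^*(X,\mathbb C)$.

\begin{prop}
Let $N\ge26$.
\begin{enumerate}
\item $S(V_{(3)})>0$ and $F(V_{(3)})\ge1265$.
\item $S(V_{(2)})>0$ and $F(V_{(2)})>0$.
\item If $U$ is $\Sigma$ or $\Sigma'$, then $S(U)\le0$ and $F(U)<0$.
\item If $U$ is $\Lambda^kV$ with $k<N/2$ or a half of $\Lambda^{N/2}V$, then $F(U)\ge\frac1{30}\dim U$.
If in addition $S(U)<0$, then $\dim U\ge14950$.
\end{enumerate}
\label{signs}
\end{prop}

\begin{proof}
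The weights of $V$ contribute $y,y,y^{-1},y^{-1}$ and $N-4$ ones. Hence
\begin{align*}
\sum_k\chi_{\Lambda^kV}\,t^k&=(1+t)^{N-4}\big((1+t)^2+tu\big)^2,\\
\sum_k\chi_{V_{(k)}}\,t^k&=(1-t^2)(1-t)^{4-N}\big((1-t)^2-tu\big)^{-2}.
\end{align*}
The second series gives
\begin{align*}
\chi_{V_{(3)}}&=\frac{N(N-1)(N+4)}6+(N+1)(N+4)\,u+3(N+4)\,u^2+4u^3,\\
\chi_{V_{(2)}}&=\frac{(N-1)(N+2)}2+2(N+2)\,u+3u^2 .
\end{align*}
With $m=\dim\Sigma$ we also have
$$
\chi_\Sigma=m\Big(1+\frac u4\Big),\qquad \chi_{\Sigma'}=m\Big(1+\frac u4\Big)(N-1+2u).
$$
The values of $S$ and $F$ are therefore as follows.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
U&S(U)&F(U)\\ \hline
V_{(3)}&\frac16(N+4)(N^2-25N-24)&\frac1{12}(N+4)(N^2-37N+792)\\
V_{(2)}&\frac12(N+2)(N-17)&\frac14(N+2)(N-25)+69\\
\Sigma&0&-\frac14m\\
\Sigma'&-8m&-\frac14(N-23)\,m
\end{array}
$$
Both entries of the first row increase for $N\ge26$, and at $N=26$ they are $10$ and $1265$.
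This proves (1), (2) and (3).

The first series g️ives
$$
\chi_{\Lambda^kV}=\binom Nk+2\binom{N-2}{k-1}u+\binom{N-4}{k-2}u^2 .
$$
The two halves of $\Lambda^{N/2}V$ have the same $\chi$, because they are exchanged by a change of sign of the
last coordinate. Put
$$
s=\frac{k(N-k)}{N(N-1)},\qquad \delta=\frac1N,\qquad \kappa=\frac{N(N-1)}{(N-2)(N-3)} .
$$
For every $U$ in (4) we get $\chi_U/\dim U=1+2s\,u+\kappa\,s(s-\delta)\,u^2$, so that
$$
\frac{S(U)}{\dim U}=1-8s,\qquad \frac{F(U)}{\dim U}=\frac12-6s+23\,\kappa\,s(s-\delta).
$$
Here $s(s-\delta)\ge0$ and $\kappa\ge1+4\delta$. Replace $\kappa$ by $1+4\delta$ and
minimize the resulting quadratic polynomial in $s$. This gives
$$
\frac{F(U)}{\dim U}\ge\frac12-\Big(\frac9{23(1+4\delta)}+3\delta+\frac{23}4\,\delta^2(1+4\delta)\Big).
$$
The expression in brackets is convex in $\delta\in[0,\frac1{26}]$. Its values at the end points are
$0.391\ldots$ and $0.464\ldots$, both less than $\frac7{15}$. So $F(U)\ge\frac1{30}\dim U$.

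If $S(U)<0$, then $s>\frac18$. For $k\le3$ we have $s\le3/N<\frac18$, so $4\le k\le N/2$.
Then $\dim U\ge\binom N4\ge\binom{26}4=14950$; this also holds for a half of $\Lambda^{N/2}V$.
\end{proof}

\subsection{The bound}

\begin{prop}
A compact irreducible hyperk\"ahler manifold of complex dimension six has $b_2\le23$.
\label{six}
\end{prop}

\begin{proof}
Suppose that $b_2\ge24$, that is, $N\ge26$. Apply $S$ to (\ref{sum}). The result is zero by
Proposition \ref{hrr}. By Proposition \ref{signs}, the contribution of $V_{(3)}$ is positive,
and those of $V_{(2)}$ and of the odd summands are non-negative. So there is a summand
$U$ as in Proposition \ref{signs}(4) with $S(U)<0$. It satisfies $F(U)\ge14950/30>498$.

Now apply $F$ to (\ref{sum}). By Proposition \ref{signs} all contributions are positive, and hence
$$
F(E)\ge F(V_{(3)})+F(U)>1265+498=1763 .
$$
This contradicts Proposition \ref{hrr}.
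\end{proof}

\begin{example}
The Hilbert cube of a K3 surface has $b_2=23$, so the bound is sharp. Its cohomology is
$V_{(3)}\oplus\Lambda^2V$ with $N=25$, see \cite{GKLR}. Thus $E=3200+800u+88u^2+4u^3$ and
$F(E)=1224$. Proposition \ref{hrr} gives $\tau=9/16$, in agreement with Corollary \ref{tau} and
the value $\rho=1/27$ from Example 1.
\end{example}

\end{document}
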